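\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\operatorname{H}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
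\newcommand{\tF}{\widetilde{F}}
\newcommand{\tphi}{\widetilde{\phi}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Hilbert irreducibility for lines on a cubic fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be the Fano variety of lines of a sufficiently general cubic fourfold over a number field. We prove that, after a
finite extension, the rational points of $F$ which lift to none of finitely many given covers of positive Kodaira
dimension are Zariski dense. This includes all nontrivial Galois covers. The main step is a theorem on self-maps of
hyperk\"ahler and Calabi--Yau manifolds which applies to the Voisin map $\phi:F\dashrightarrow F$: the iterates of a
curve with dense orbit satisfy no common algebraic differential equation. For a very general cubic we also determine the
$\phi$-periodic subvarieties of $F^s$ that dominate every factor, and the rational maps that commute with an iterate of
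$\phi$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $X\subset\PP^5$ be a smooth cubic fourfold containing no plane. Its lines form a hyperk\"ahler fourfold $F$, on which
Voisin \cite{voisin} found a rational self-map
\[\phi:F\dashrightarrow F\]
of degree 16. It is defined by $X\cap\Pi=2\ell+\phi(\ell)$, where $\Pi$ is the plane tangent to $X$ along a general line
$\ell$. Amerik \cite{amerik} computed the action of $\phi$ on cohomology, and Gounelas and Kouvidakis \cite{gk} described
its fixed surface and how that surface meets the indeterminacy locus. This paper is about the orbits of $\phi$ and the
rational points they produce.

Amerik and Voisin \cite{av} proved that if $X$ is defined over a number field and is sufficiently general, then $F$ has
geometric Picard number one and its rational points are potentially dense. A recent preprint \cite{density} extends
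potential density to all smooth cubic fourfolds. The next question is whether Hilbert's irreducibility theorem holds on
$F$: are there rational points which lift to none of finitely many given covers? Since $F$ is simply connected, the work
of Corvaja and Zannier \cite{cz} suggests that there should be. Among varieties with trivial canonical bundle, such results
are known for abelian varieties \cite{zannier, cdjlz} and for many K3 surfaces \cite{cz, demeio, gm}. The proofs use a
group law or elliptic fibrations, and neither is available on $F$ when the Picard number is one. Our main result is the
following.

\begin{thmA}
Let $X$ be a cubic fourfold over a number field, sufficiently general in the sense of \cite{av}. There is a finite
extension $k$ of that field with the following property. If $\pi_i:Y_i\to F$ are finitely many generically finite dominant
morphisms over $k$, and each $Y_i$ has positive Kodaira dimension, then
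\[F(k)\setminus\bigcup_i\pi_i(Y_i(k))\]
is Zariski dense in $F$. The condition on $Y_i$ holds whenever $\pi_i$ is Galois of degree at least two.
\end{thmA}

A finite normal cover of an abelian variety has positive Kodaira dimension exactly when it is ramified, so this is the
analogue for $F$ of the theorem of \cite{cdjlz}. We know of no earlier result of this kind for a simply connected variety
with trivial canonical bundle and Picard number one. It falls short of the full Hilbert property, because it says nothing
about covers of Kodaira dimension zero. The map $\phi$ is such a cover, and points obtained by iterating $\phi$ lift to it.

The proof is by contradiction. We iterate an abelian surface in $F$. If every iterate lifted to one of the $Y_i$, up to
isogeny, then the iterates would also lift to certain varieties of general type. By a theorem of Demailly \cite{demailly},
their entire curves would satisfy a fixed algebraic differential equation. In Section \ref{sec:jets} we show that this is
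impossible, for a large class of maps.

\begin{thmB}
Let $Y$ be a projective hyperk\"ahler or strict Calabi--Yau manifold. Let $f:Y\dashrightarrow Y$ be a dominant rational map
such that no nonzero pseudoeffective class in $\Pic(Y)$ is periodic under $f^*$. If $\gamma$ is a nonconstant holomorphic
curve in $Y$ with Zariski dense orbit, then for every $r$ the $r$-jets of the curves $f^n\circ\gamma$ are Zariski dense in
the space of all $r$-jets of curves in $Y$.
\end{thmB}

The hypothesis holds for every map of degree at least two if $Y$ has Picard number one. It also holds for every
positive entropy automorphism of a hyperk\"ahler manifold without periodic divisors. Theorem B is a statement of
non-integrability in the spirit of the Galois theory of Malgrange, which Casale \cite{casale} worked out for self-maps of
$\PP^1$. We deduce Theorem A from it in Section \ref{sec:covers}, in the generality of Theorem \ref{thm:hit}.

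As a second application, in Sections \ref{sec:products} and \ref{sec:commuting} we find all algebraic relations between
dense orbits of $\phi$. The model here is the theorem of Medvedev and Scanlon \cite{ms} on polynomials in one variable.

\begin{thmC}
Let $X\subset\PP^5_{\CC}$ be a very general cubic and let $\phi$ act diagonally on $F^s$.
\begin{enumerate}
\item A periodic subvariety of $F^s$ that dominates every factor is, after reordering the factors, a product of closures
of sets of the form
\[\{(x,\phi^{a_2}(x),\ldots,\phi^{a_t}(x))\}\subset F^t,\qquad t\geq1,\ a_i\geq0.\]
\item If $\ell_1,\ldots,\ell_s\in F$ have Zariski dense orbits, then $(\ell_1,\ldots,\ell_s)$ has Zariski dense orbit in
$F^s$ if and only if the orbits of the $\ell_i$ are pairwise disjoint.
\item A dominant rational self-map of $F$ that commutes with $\phi^m$ for some $m\geq1$ is an iterate of $\phi$.
\end{enumerate}
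\end{thmC}

\section{Background and Notation}\label{sec:background}

Varieties are geometrically integral, and are over $\CC$ unless a subfield is specified. The Kodaira dimension $\kappa$ of
a variety is that of a smooth projective model. A generically finite map is \textit{Galois} if the extension of function
fields over $\CC$ is Galois.

Let $Y$ be a simply connected projective manifold of dimension $N\geq2$ with a Ricci-flat K\"ahler metric. It is
\textit{hyperk\"ahler} if the holonomy is $\mathrm{Sp}(N/2)$ and \textit{strict Calabi--Yau} if the holonomy is
$\mathrm{SU}(N)$. We write $\omega$ for the holomorphic symplectic form in the first case and for the holomorphic volume
form in the second. The complexified holonomy group $G$ is $\mathrm{Sp}_N(\CC)$ or $\mathrm{SL}_N(\CC)$ respectively.

A dominant map $f:Y\dashrightarrow Y$ multiplies the volume form by a nonzero constant. It is therefore \'etale on its
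domain of definition $U$, whose complement has codimension at least two. In particular $f^*:\Pic(Y)\to\Pic(U)=\Pic(Y)$
satisfies $(f^n)^*=(f^*)^n$. Note that $\Pic(Y)$ is a lattice.

\begin{definition}
The pair $(Y,f)$ is \textit{admissible} if no nonzero pseudoeffective class in $\Pic(Y)$ is periodic under $f^*$. An
\textit{admissible product} is a product $Y=\prod Y_i$, $f=\prod f_i$ of admissible pairs.
\end{definition}

If $(Y,f)$ is admissible, so is $(Y,f^n)$ for $n\geq1$. An admissible product again has no nonzero periodic
pseudoeffective class, since $\Pic(Y)=\bigoplus\Pic(Y_i)$ and the components of a pseudoeffective class are
pseudoeffective.

\begin{lemma}\label{lem:examples}
The pair $(Y,f)$ is admissible in the following cases.
\begin{enumerate}
\item $\Pic(Y)\cong\ZZ$ and $\deg f\geq2$.
\item $Y$ is hyperk\"ahler and $f$ is an automorphism of positive entropy with no periodic prime divisor.
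\end{enumerate}
\end{lemma}
\begin{proof}
For (1), let $H$ be very ample and write $f^*H=dH$. B\'ezout's inequality gives $d^N\geq\deg f$, so $d\geq2$.

For (2), let $L$ be a periodic pseudoeffective class and $q$ the Beauville--Bogomolov form. The negative part of the
divisorial Zariski decomposition of $L$ is periodic, hence zero. So $q(L)\geq0$ by \cite{boucksom}. On the other hand,
$f^*$ has two isotropic eigenvectors in $\Pic(Y)\otimes\mathbf{R}$ with eigenvalues $\lambda>1$ and $\lambda^{-1}$. The
class $L$ is orthogonal to the hyperbolic plane they span, so $L=0$ by the Hodge index theorem.
\end{proof}

Let $a$ be a rational map from a variety to $Y$, or a holomorphic map from a connected open subset of $\CC$ to $Y$. We
call the latter a \textit{holomorphic curve}, and an \textit{entire curve} if it is defined on $\CC$. We say that $a$ has
\textit{Zariski dense orbit} if the image of each of $a,\ f\circ a,\ f^2\circ a,\ldots$ meets $U$, so that the next map is
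defined, and the union of these images is Zariski dense. The same terminology applies to points.

The following is the only use we make of the generality assumption in Theorem A. It is what the proof of potential density
in \cite{av} establishes.

\begin{theorem}[\cite{av}]\label{thm:av}
If $X$ is a sufficiently general cubic fourfold over a number field, then $\Pic(F_{\CC})\cong\ZZ$, and $F$ contains a
surface, defined over a number field and birational to an abelian surface, whose orbit under $\phi$ is Zariski dense.
\end{theorem}

We denote by $J^rY\to Y$ the bundle of $r$-jets of germs $(\CC,0)\to Y$, so that $J^1Y=T_Y$. A closed subset of $J^rY$ is a
\textit{cone} if it is stable under the rescalings $t\mapsto ct$ of the parameter. It is \textit{horizontal} if all its
irreducible components dominate $Y$. The \textit{jets of} a holomorphic curve $\gamma$ are those of the germs $t\mapsto
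\gamma(t_0+ct)$, for all $t_0$ and all $c\neq0$. A jet is \textit{immersive} if its first derivative is nonzero.

We will need the following three results.

\begin{theorem}[{\cite[Theorem 1.2]{cp}}]\label{thm:cp}
If $Y$ is a projective manifold with $K_Y$ pseudoeffective, then every torsion-free quotient of $\Omega_Y^{\otimes m}$ has
pseudoeffective determinant.
\end{theorem}

\begin{theorem}[\cite{demailly}]\label{thm:demailly}
If $Z$ is a projective manifold of general type, then for all large $r$ there is a proper closed cone in $J^rZ$ that
contains the jets of all entire curves in $Z$.
\end{theorem}

\begin{theorem}[Hilbert; {\cite[Theorem 1.3]{cdjlz}}]\label{thm:cdjlz}
Let $k$ be a finitely generated field of characteristic zero. Let $A$ be $\PP^1_k$ or an abelian variety with $A(k)$
Zariski dense. Given finitely many finite surjective morphisms from normal varieties to $A$, none of them \'etale, the
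points of $A(k)$ that lift to a $k$-point of none of these varieties are Zariski dense.
\end{theorem}

\section{The Jets of an Orbit}\label{sec:jets}

In this section $(Y,f)=\prod(Y_i,f_i)$ is an admissible product. Theorems A and B only need the case of one factor. Let
$\Lambda_i=\CC^{N_i}$, with its standard symplectic or volume form, and put $\Lambda=\bigoplus\Lambda_i$ and $G=\prod G_i$.

Fix $r\geq1$. Let $J_i$ be the group of $r$-jets of automorphisms of the germ $(\Lambda_i,0)$ that preserve the form. By
Darboux's theorem and its analogue for volume forms, the $r$-jets of charts $(\Lambda_i,0)\to Y_i$ that pull $\omega_i$ back
to the standard form make up a principal $J_i$-bundle. The product of these is a principal bundle $P\to Y$ with group
$J=\prod J_i$. For a finite-dimensional algebraic representation $V$ of $J$, we denote the associated vector bundle by
\[\cV=P\times^JV.\]

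The group $J$ is the semidirect product of $G$ and a unipotent group with Lie algebra
\[\fn=\bigoplus_i\bigoplus_{2\leq j\leq r}\fg_{i,j},\]
where $\fg_{i,j}$ is the space of form-preserving vector fields on $\Lambda_i$ whose coefficients are homogeneous of
degree $j$. This space is $\Sym^{j+1}\Lambda_i^\vee$ in the symplectic case and the traceless part of
$\Sym^j\Lambda_i^\vee\otimes\Lambda_i$ in the other. In both cases it is an irreducible $G_i$-module. We choose
coordinates on $\Lambda_i$ so that, in the symplectic case, $x_1,x_2$ are a conjugate pair. As
$[x_2^2\partial_1,x_1^j\partial_2]\neq0$, irreducibility gives $[\fg_{i,2},\fg_{i,j}]=\fg_{i,j+1}$. So for $r\geq2$ we have
\begin{equation}\label{eq:abelianisation}
\fn/[\fn,\fn]=\bigoplus_i\fg_{i,2},
\end{equation}
a sum of pairwise non-isomorphic irreducible $G$-modules.

\begin{lemma}\label{lem:transitive}
The group $J_i$ acts transitively on the immersive $r$-jets of curves at $0\in\Lambda_i$.
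\end{lemma}
\begin{proof}
Using $G_i$ we may assume that the first derivative is the basis vector $e_1$. Suppose the jet is $te_1+t^jv$ modulo
$t^{j+1}$, with $j\geq2$. If $\xi\in\fg_{i,j}$ satisfies $\xi(e_1)=v$, then $\exp(-\xi)$ removes the term $t^jv$. So it is
enough that evaluation at $e_1$ maps $\fg_{i,j}$ onto $\Lambda_i$. In the symplectic case this holds because a homogeneous
polynomial of degree $j+1$ can have any differential at $e_1$. In the other case use the fields $x_1^j\partial_l$ for
$l\neq1$ and $x_1^j\partial_1-jx_1^{j-1}x_2\partial_2$.
\end{proof}

The next statement extends the Bochner principle from tensors to jets and does not involve $f$. Closely related results
were obtained by Song \cite{song}.

\begin{proposition}\label{prop:bochner}
For every $V$ as above, the natural inclusion $V^J\subset\HH^0(Y,\cV)$ is an equality.
\end{proposition}
\begin{proof}
If $V$ is irreducible, then $\fn$ acts trivially, and the claim is the Bochner principle for the holonomy group of $Y$
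\cite{beauville}. In general we use induction on $\dim V$. Let $V'\subset V$ be an irreducible submodule and let
$s\in\HH^0(Y,\cV)$. By induction the image of $s$ in $\cV/\cV'$ is an invariant vector $v\in(V/V')^J$. If $v=0$ we are in
the irreducible case. Otherwise we replace $V$ by the preimage of $\CC v$. We then have an extension
\[0\longrightarrow V'\longrightarrow V\longrightarrow\CC\longrightarrow0\]
and $s$ maps to $1$. If this extension of $J$-modules splits, we again reduce to $V'$.

Suppose it does not split. It splits over $G$, and $\fn$ then acts through a nonzero $G$-linear map
$\fn/[\fn,\fn]\to V'$. By \eqref{eq:abelianisation} this map is the projection onto some $\fg_{i,2}\cong V'$. The affine
space in $V$ over $1$ is thus isomorphic, as a $J$-space, to the space of form-preserving 2-jets on $\Lambda_i$ modulo
$G_i$. Restricting $s$ to a slice $Y_i\subset Y$, we obtain at each point of $Y_i$ a 2-jet of chart, well defined up to
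linear maps and depending holomorphically on the point. This defines a holomorphic connection on $T_{Y_i}$, so the rational
Chern classes of $Y_i$ vanish \cite{atiyah}. But a compact Ricci-flat K\"ahler manifold with $\mathrm{c}_2=0$ is flat,
which contradicts the assumption on the holonomy.
\end{proof}

As $f$ is \'etale on $U$, it induces a map $J^rY|_U\to J^rY$ that is an isomorphism on fibres. We denote it again by $f$.
Note also that $J^rY=P\times^JM$, where $M\cong\Lambda^r$ is the space of $r$-jets of curves at $0\in\Lambda$.

\begin{proposition}\label{prop:cones}
Let $\cW\subset J^rY$ be a horizontal cone with $f(\cW|_U)\subset\cW$. Then $\cW=P\times^JW$ for a $J$-stable closed subset
$W\subset M$.
\end{proposition}
\begin{proof}
Rescaling the parameter grades the coordinate ring of $M$ by finite-dimensional $J$-modules $V_m$. The bundles $\cV_m$ are
the Green--Griffiths bundles of jet differentials. The ideal of the reduced cone $\cW$ is the sum of subsheaves
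$\cI_m\subset\cV_m$, and these are saturated because $\cW$ is horizontal. We must show that each $\cI_m$ comes from a
submodule of $V_m$. We may assume that its rank $\rho$ is positive.

Over $U$, pullback gives an isomorphism $f^*\cV_m\cong\cV_m$ that takes $f^*\cI_m$ into $\cI_m$. Both subsheaves are
saturated of rank $\rho$, so they are equal. Hence the line bundle $L=\det\cI_m$ satisfies $f^*L=L$ in $\Pic(Y)$.

There is a nonzero map $L\to\bigwedge^\rho\cV_m$. Using a composition series of $\bigwedge^\rho V_m$, we obtain a nonzero
map from $L$ to the bundle associated with an irreducible $G$-module. As $G$ is a reductive subgroup of
$\mathrm{SL}(\Lambda)$, that bundle is a direct summand of some $\Omega_Y^{\otimes l}$. Let $L'$ be the saturation of $L$
in $\Omega_Y^{\otimes l}$. The quotient by $L'$ has determinant $(L')^{-1}$, which is pseudoeffective by Theorem
\ref{thm:cp}. So $L^{-1}$ is pseudoeffective, and admissibility implies that $L$ is trivial.

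The map $L\to\bigwedge^\rho\cV_m$ is now a global section. By Proposition \ref{prop:bochner} it is a $J$-invariant vector of
$\bigwedge^\rho V_m$. At a general point of $Y$ this is the Pl\"ucker vector of the fibre of $\cI_m$, so it defines a
submodule of $V_m$. The corresponding subbundle agrees with $\cI_m$ generically, hence everywhere.
\end{proof}

\begin{corollary}\label{cor:onefactor}
Let $(Y,f)$ be an admissible pair. A horizontal cone $\cW\subset J^rY$ with $f(\cW|_U)\subset\cW$ either equals $J^rY$ or
contains no immersive jet.
\end{corollary}
\begin{proof}
Combine Proposition \ref{prop:cones} with Lemma \ref{lem:transitive}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Each $\gamma_n=f^n\circ\gamma$ is a holomorphic curve because $Y$ is projective, and it is nonconstant because $f$ is
\'etale on $U$. Outside a discrete set of parameters, the jets of $\gamma_n$ are immersive and lie over $U$. Let $\cW'$ be
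the Zariski closure of the jets of all the $\gamma_n$. Then $\cW'$ is a cone, $f(\cW'|_U)\subset\cW'$, and each component
of $\cW'$ contains an immersive jet.

Let $\cW$ be the union of the components of $\cW'$ that dominate $Y$. It is nonempty since the orbit of $\gamma$ is dense,
and $f(\cW|_U)\subset\cW$ since $f$ is dominant. Corollary \ref{cor:onefactor} gives $\cW=J^rY$.
\end{proof}

\begin{remark}
Some hypothesis on $f$ is needed. On the Kummer surface of an abelian surface, the map induced by multiplication by $3$
takes images of straight lines to images of straight lines, and these satisfy a differential equation of order two.
\end{remark}

\section{Covers and Rational Points}\label{sec:covers}

Throughout this section $(Y,f)$ is an admissible pair and $\Omega$ is the holomorphic volume form of $Y$. We fix finitely
many generically finite dominant morphisms $\pi_i:Y_i\to Y$ with $\kappa(Y_i)>0$, and a dense open set $Y^\circ\subset Y$
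over which they are all finite and \'etale.

For $j\geq0$, let $U_j\subset Y$ be the dense open set of points $y$ for which $y,f(y),\ldots,f^j(y)$ are successively
defined and lie in $Y^\circ$. For each sequence of indices $(i_0,\ldots,i_j)$ we form the finite \'etale cover
\begin{equation}\label{eq:fibreproduct}
\{(y,y_0,\ldots,y_j): y\in U_j,\ y_l\in Y_{i_l},\ \pi_{i_l}(y_l)=f^l(y)\}\longrightarrow U_j.
\end{equation}

\begin{lemma}\label{lem:generaltype}
There is a $j$ such that all connected components of all the covers \eqref{eq:fibreproduct} are of general type.
\end{lemma}
\begin{proof}
Since $\kappa(Y_i)>0$, there are an integer $m\geq1$ and nonconstant rational functions $g_i$ on $Y_i$ such that
$g_i\,\pi_i^*\Omega^{\otimes m}$ is regular on a smooth projective model of $Y_i$. Consider the open subset of $Y_i$ where
$\pi_i$ is \'etale and $dg_i$ is regular and nonzero. Let $\cW_0\subset T_Y$ be the closure of the union of the images of
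the bundles $\ker dg_i$ over these open sets. This is a horizontal cone of codimension one.

Define $\cW_{l+1}$ to be the union of the horizontal components of the closure of $\cW_0\cap f^{-1}(\cW_l)$. Over a general
point $y$, the fibre of $\cW_l$ consists of the vectors $v\in T_yY$ with $v,df(v),\ldots,df^l(v)\in\cW_0$. The $\cW_l$
decrease, so $\cW_j=\cW_{j+1}$ for some $j$. Then $f(\cW_j|_U)\subset\cW_j$. By Corollary \ref{cor:onefactor} with $r=1$,
the cone $\cW_j$ is the zero section.

Let $Z$ be a smooth projective model of a component of \eqref{eq:fibreproduct}, and put $h_l=g_{i_l}(y_l)\in\CC(Z)$. The
maps $Z\dashrightarrow Y_{i_l}$ are dominant, and $f$ multiplies $\Omega$ by a nonzero constant. Hence the forms
\[\Omega^{\otimes m},\quad h_0\,\Omega^{\otimes m},\quad\ldots,\quad h_j\,\Omega^{\otimes m}\]
are regular on $Z$, where $\Omega$ is pulled back by $y$. At a general point of $Z$, a tangent vector killed by all the
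$dh_l$ maps into $\cW_j$, so it is zero. Thus $|mK_Z|$ defines a generically finite map.
\end{proof}

\begin{theorem}\label{thm:hit}
Suppose that $Y$, $f$ and the $\pi_i$ are defined over a finitely generated field $k\subset\CC$. Let $A$ be $\PP^1_k$ or an
abelian variety with $A(k)$ Zariski dense. Suppose there is a nonconstant rational map $a:A\dashrightarrow Y$ over $k$ with
Zariski dense orbit. Then
\[\Sigma=Y(k)\setminus\bigcup_i\pi_i(Y_i(k))\]
is Zariski dense in $Y$.
\end{theorem}
\begin{proof}
Suppose not. We may then choose $Y^\circ$ to be defined over $k$ and disjoint from $\Sigma$. Put $a_n=f^n\circ a$.

We claim that if the image of $a_n$ meets $Y^\circ$, then there is a connected finite \'etale cover $A'\to A_{\CC}$ on
which $a_n$ lifts to a rational map to some $Y_i$. To see this, pull the $\pi_i$ back to finite \'etale covers of the dense
open set $a_n^{-1}(Y^\circ)\subset A$. Every $k$-point of this open set lifts to a $k$-point of one of these covers. A
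connected component which has a $k$-point is geometrically integral, since it is smooth. By Theorem \ref{thm:cdjlz}, the
normalisation of $A$ in one of the geometrically integral components is \'etale over $A$. This proves the claim.

Choose an entire curve $c:\CC\to A_{\CC}$ with Zariski dense image. We take the standard inclusion if $A=\PP^1$, and a very
general one-parameter subgroup otherwise. Then $\gamma=a\circ c$ is a nonconstant entire curve in $Y$ with Zariski dense
orbit. Write $\gamma_n=f^n\circ\gamma$.

Take $j$ as in Lemma \ref{lem:generaltype}. The covers \eqref{eq:fibreproduct} have finitely many components $Z^\circ$ in
total. Choose a smooth projective compactification $Z$ of each. For $r$ large, Theorem \ref{thm:demailly} gives proper
closed cones $\cW_Z\subset J^rZ$ containing the jets of all entire curves in $Z$. The maps $J^rZ^\circ\to J^rU_j$ are
finite. So the images of the $\cW_Z|_{Z^\circ}$, together with the part of $J^rY$ over $Y\setminus U_j$, form a proper
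closed subset $\cW\subset J^rY$.

We show that $\cW$ contains the jets of every $\gamma_n$. This is clear if $\gamma_n$ misses $U_j$. Otherwise the images of
$a_n,\ldots,a_{n+j}$ all meet $Y^\circ$. By the claim, each of these maps lifts to some $Y_i$ on a common connected finite
\'etale cover $A'\to A_{\CC}$. Together these lifts give a rational map $A'\dashrightarrow Z^\circ$ over $a_n$, for one of
the components $Z^\circ$. The curve $c$ lifts to $A'$, still with Zariski dense image. So $\gamma_n$ lifts to an entire
curve in $Z$, and its jets lie in $\cW$. This contradicts Theorem B.
\end{proof}

\begin{lemma}\label{lem:galois}
If $\Pic(Y)\cong\ZZ$, then every Galois cover of $Y$ of degree at least two is of general type.
\end{lemma}
\begin{proof}
Let $\pi:Z\to Y$ be a smooth projective model of the cover. Its branch divisor $\Delta$ is nonzero, by purity and because
$Y$ is simply connected. So $\Delta$ is ample. A component of $\pi^*\Delta$ is either contracted by $\pi$ or dominates a
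component of $\Delta$. In the second case $\pi$ is ramified along it, as $\pi$ is Galois. In both cases $\pi^*\Omega$
vanishes along it. Hence a multiple of the canonical divisor $\operatorname{div}(\pi^*\Omega)$ is at least $\pi^*\Delta$,
and $K_Z$ is big.
\end{proof}

\begin{proof}[Proof of Theorem A]
The pair $(F,\phi)$ is admissible by Theorem \ref{thm:av} and Lemma \ref{lem:examples}. Theorem \ref{thm:av} also gives an
abelian surface $A$ and a map $a:A\dashrightarrow F$ with Zariski dense orbit. Choose a number field $k$ over which they
are defined and for which $A(k)$ is Zariski dense. This field does not depend on the covers. We conclude by Theorem
\ref{thm:hit} and Lemma \ref{lem:galois}.
\end{proof}

\section{Periodic Subvarieties of Products}\label{sec:products}

We return to the complex numbers. A subvariety $Z$ is \textit{invariant} under a rational map if the map is defined at the
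generic point of $Z$ and takes $Z$ dominantly to itself. It is \textit{periodic} if it is invariant under an iterate. We
begin by showing that an admissible product preserves only the obvious covering families.

\begin{proposition}\label{prop:families}
Let $(Y,f)=\prod(Y_i,f_i)$ be an admissible product and $g:B\dashrightarrow B$ a dominant self-map of any variety. Let
$Z\subset B\times Y$ be invariant under $g\times f$ and dominate both $B$ and $Y$. Then there is a set of indices $I$ such
that the general fibre of $Z\to B$ is a finite union of subvarieties $\prod_{i\in I}Y_i\times\{\mathrm{point}\}$.
\end{proposition}
\begin{proof}
Let $Z^\circ\subset Z$ be a dense open set that is smooth over $B$, of relative dimension $e$. Let $I$ be the set of $i$
for which the projection to $Y_i$ has nonzero differential on $T_{Z^\circ/B}$. Each component of a general fibre is
contained in some $\prod_{i\in I}Y_i\times\{\mathrm{point}\}$. So it suffices to prove $e\geq\sum_{i\in I}N_i$.

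The $r$-jets of curves in the fibres of $Z^\circ\to B$ form an irreducible variety of dimension $\dim Z+re$. The closure
$\cW$ of its image in $J^rY$ is a horizontal cone with $f(\cW|_U)\subset\cW$. A general jet in $\cW$ has immersive
projection to $Y_i$ for all $i\in I$. By Lemma \ref{lem:transitive}, its orbit under $J$ has dimension at least
$r\sum_{i\in I}N_i$. Proposition \ref{prop:cones} gives
\[r\sum_{i\in I}N_i\leq\dim\cW\leq\dim Z+re,\]
and we let $r$ tend to infinity.
\end{proof}

\begin{corollary}\label{cor:pairs}
Let $Z$ be a periodic subvariety of an admissible product $\prod Y_i$ that dominates each factor. For $i\neq j$, the image
of $Z$ in $Y_i\times Y_j$ is either everything or generically finite over both factors. If it is everything for all
$i\neq j$, then $Z=\prod Y_i$.
\end{corollary}
\begin{proof}
Passing to an iterate, we may assume that $Z$ is invariant. Let $C$ be any minimal set of indices such that the image $Z_C$
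of $Z$ in $\prod_{i\in C}Y_i$ is a proper subvariety. For $c\in C$, minimality allows us to apply Proposition
\ref{prop:families} to $Z_C$ with $B=Y_c$. As $Z_C$ is proper, some $j\in C\setminus\{c\}$ does not belong to $I$. The image
of $Z$ in $Y_c\times Y_j$ is then generically finite over $Y_c$. So $C=\{c,j\}$. As $c$ was arbitrary, both claims follow.
\end{proof}

It remains to study correspondences. In the following $(Y,f)$ is an admissible pair and $K=\CC(Y)$.

\begin{lemma}\label{lem:finite}
Let $p:\Gamma\dashrightarrow Y$ be generically finite and dominant. Let $h:\Gamma\dashrightarrow\Gamma$ be dominant with
$p\circ h=f\circ p$. Then $h^n$ factors through $p$ for all large $n$.
\end{lemma}
\begin{proof}
Let $L=\CC(\Gamma)\supset K$ and $\tau=h^*$, so that $\tau$ restricts to $f^*$ on $K$. The composite fields
$K\cdot\tau^nL$ decrease, so they are eventually equal to a field $L'$ with $L'=K\cdot\tau L'$. We must show $L'=K$.

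The surjection $K\otimes_{\tau K}\tau L'\to L'$ is an isomorphism, as both sides have dimension $[L':K]$ over $K$. Let
$Y'\to Y$ be the normalisation in $L'$. Since $f$ is \'etale on $U$, we obtain $f^*Y'\cong Y'$ over $U$. So the reduced
branch divisor $\Delta$ of $Y'\to Y$ satisfies $f^*\Delta=\Delta$, and admissibility gives $\Delta=0$. By purity $Y'\to Y$
is \'etale, hence an isomorphism.
\end{proof}

\begin{remark}
Suppose the $f_i$ are birational, as in Lemma \ref{lem:examples}(2). Then Lemma \ref{lem:finite} shows that the
correspondences in Corollary \ref{cor:pairs} are graphs of birational maps that conjugate an iterate of $f_i$ to the same
iterate of $f_j$.
\end{remark}

\section{Maps Commuting with the Voisin Map}\label{sec:commuting}

In this section $X$ is a very general cubic fourfold, $\sigma$ is the symplectic form of $F$, and $H_F$ is the Pl\"ucker
class, which generates $\Pic(F)$. We use the following facts from \cite{voisin, amerik, osy}; for the geometry of $S$ and
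of its exceptional divisor see also \cite[Sections 2, 4 and 5]{gk}.
\begin{enumerate}
\item The lines of second type form a smooth irreducible surface $S\subset F$ with $\mathrm{c}_1(K_S)=3H_F|_S$ rationally.
In particular $S$ is of general type.
\item The map $\phi$ lifts to a morphism $\tphi:\tF=\Bl_SF\to F$, and $\phi^*\sigma=-2\sigma$.
\item The exceptional divisor $E$ satisfies $\tphi_*E=60H_F$. So $D=\tphi(E)$ is a prime divisor.
\item The fibres $E_s$ of $E\to S$ map birationally onto rational curves of primitive class, and these curves are distinct
for distinct $s$.
\end{enumerate}
Moreover $F$ has no birational self-map other than the identity. Indeed, such a map is an isomorphism in codimension one
and preserves $H_F$, so it is an automorphism. It then comes from a projective automorphism of $X$ by \cite{charles}, and a
general cubic has no nontrivial one.

For a dominant map $u:F\dashrightarrow F$, let $\Br(u)$ be the set of prime divisors over which the extension of function
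fields ramifies. Consider a valuation lying over a prime divisor, with ramification index $e$. The form $\sigma^2$ vanishes
to order $e-1$ along it. As $F$ is smooth, $e=1$ if and only if the valuation is that of a prime divisor of $F$. It
follows that
\begin{equation}\label{eq:branch}
\Br(u\circ v)=\Br(u)\cup u(\Br(v)).
\end{equation}

The monodromy group of $\phi$ has also been determined by F.~Giovenzana and L.~Giovenzana. We give a proof because we need
the local monodromy.

\begin{lemma}\label{lem:monodromy}
The map $E\to D$ is birational and $\Br(\phi)=\{D\}$. The local monodromy of $\phi$ around $D$ is a transposition, and the
monodromy group of $\phi$ is the symmetric group on 16 letters.
\end{lemma}
\begin{proof}
The form $\tphi^*\sigma|_E$ is pulled back from $S$. So the curves $\tphi(E_s)$ through a general point of $D$ are tangent
to the kernel of $\sigma|_D$, which is a foliation of rank one. There is thus only one such curve, and (4) shows that
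$E\to D$ is birational.

The Jacobian divisor of $\tphi$ is $E$ with multiplicity one. This gives the branch locus and the local monodromy. As $F$
is simply connected, the monodromy group is generated by conjugates of this transposition. A transitive group generated by
transpositions is the full symmetric group.
\end{proof}

\begin{lemma}\label{lem:Dnotperiodic}
No dominant map $w:F\dashrightarrow F$ of degree at least two takes $D$ to itself.
\end{lemma}
\begin{proof}
Write $w^*\sigma=\mu\sigma$, so that $|\mu|^4=\deg w>1$. Suppose $w(D)=D$. By Lemma \ref{lem:monodromy}, $w$ induces a
dominant self-map of the $\PP^1$-bundle $E\to S$. Since $S$ is not uniruled, it descends to a dominant self-map of $S$. This
map multiplies $\sigma|_S$ by $\mu$, and $\sigma|_S\neq0$ because $\sigma|_D\neq0$. But a dominant self-map of a variety of
general type is birational of finite order, a contradiction.
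\end{proof}

\begin{proposition}\label{prop:commuting}
If a dominant map $u:F\dashrightarrow F$ commutes with $\phi^m$ for some $m\geq1$, then $u$ is an iterate of $\phi$.
\end{proposition}
\begin{proof}
We use induction on $\deg u$. If $\deg u=1$, then $u$ is the identity, so let $\deg u\geq2$. Lemma \ref{lem:finite},
applied with $p=u$ and $f=h=\phi^m$, gives a positive multiple $n$ of $m$ and a map $v$ with $v\circ u=\phi^n$. Dominant
maps can be cancelled on the right. It follows that $u\circ v=\phi^n$ and that $v$ commutes with $\phi^m$.

Put $D_j=\phi^j(D)$. By \eqref{eq:branch},
\[\Br(v)\subset\Br(\phi^n)=\{D_0,\ldots,D_{n-1}\},\qquad D\in\Br(u)\cup u(\Br(v)).\]
Lemma \ref{lem:Dnotperiodic} gives $u(D_j)\neq D$ for all $j\geq0$. Hence $D\in\Br(u)$.

A general fibre of $\phi^n$ carries two partitions preserved by the monodromy group. The first consists of 16 fibres
$B_1,\ldots,B_{16}$ of $\phi^{n-1}$. The second consists of fibres of $v$. Let $g$ be a local monodromy around $D$. By
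Lemma \ref{lem:monodromy} we may assume that it exchanges $B_1$ and $B_2$ and preserves the other $B_l$. These other blocks
lie over prime divisors $\Delta$ with $\phi(\Delta)=D$. No such $\Delta$ is one of the $D_j$, by Lemma
\ref{lem:Dnotperiodic}. So $\Delta\notin\Br(\phi^{n-1})$, and $g$ fixes $B_3,\ldots,B_{16}$ pointwise.

Since $D\in\Br(u)$, the element $g$ moves some block $B$ of the second partition. Then $B$ contains no fixed point of $g$,
so $B\subset B_1\cup B_2$. Suppose $B$ meets both $B_1$ and $B_2$. The monodromy group is 2-transitive on the $B_l$, so
some translate $B'$ of $B$ lies in $B_1\cup B_3$ and meets both. As $g$ fixes a point of $B'$, we have $gB'=B'$. But $gB'$
meets $B_2$, a contradiction.

Hence $B$ lies in a single $B_l$, and by transitivity the second partition refines the first. This means that
$\phi^{n-1}=u'\circ v$ for a dominant rational map $u'$. Cancelling $v$, we find that $u=\phi\circ u'$ and that $u'$
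commutes with $\phi^m$. We conclude by induction.
\end{proof}

\begin{proof}[Proof of Theorem C]
Part (3) is Proposition \ref{prop:commuting}.

For (1), first let $\Gamma\subsetneq F\times F$ be invariant under $h=\phi^m\times\phi^m$ and dominate both factors. By
Corollary \ref{cor:pairs} the projections $p_1,p_2$ of $\Gamma$ are generically finite. By Lemma \ref{lem:finite} we have
$\phi^{mn}\circ p_2=u\circ p_1$ for some $n$ and some dominant map $u$. Composing with $h$ shows that $u$ commutes with
$\phi^m$, so $u=\phi^a$ for some $a$. Then $\Gamma=h^n(\Gamma)$ is the closure of $\{(\phi^{mn}(x),\phi^a(x))\}$. Thus on
$\Gamma$ one coordinate is an iterate of $\phi$ applied to the other.

Now let $Z\subset F^s$ be as in (1). Call two indices related if they are equal or if $Z$ does not dominate the product of
the two corresponding factors. By Corollary \ref{cor:pairs} this is an equivalence relation, and $Z$ is generically finite
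and dominant over the product of the factors indexed by a set of representatives. Comparing dimensions, $Z$ is the product
of its projections to the equivalence classes. Within one class, ``$x_j$ is an iterate of $\phi$ applied to $x_i$'' is a
total preorder on the coordinates. Choosing a least element gives the stated form.

For (2), if $\phi^a(\ell_i)=\phi^b(\ell_j)$ with $i\neq j$, then the whole orbit of $(\ell_1,\ldots,\ell_s)$ satisfies this
relation and is not dense. Conversely, suppose the orbits are pairwise disjoint. The closures of the tails of the orbit of
$(\ell_1,\ldots,\ell_s)$ decrease, so they stabilise at a closed set whose components are permuted cyclically by $\phi$.
Let $Z$ be one of these components. It is periodic, and it dominates each factor because each $\ell_i$ has dense orbit. If
$Z\neq F^s$, then by (1) a relation $x_j=\phi^a(x_i)$ with $i\neq j$ holds on $Z$. Evaluating it at a point of the orbit
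that lies on $Z$ shows that the orbits of $\ell_i$ and $\ell_j$ meet. Hence $Z=F^s$.
\end{proof}

\end{document}
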